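\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}{Definition}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\lev}{\operatorname{lev}}

\begin{document}

\title{Covering Minor-Free Graphs by Polynomially Many Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{tree cover} approximates a metric by the minimum of a few tree metrics. Bartal, Fandina and Neiman asked whether minor-free graphs have tree covers with distortion $1+\epsilon$ whose size is independent of the number of vertices. They do, but the known construction for $K_r$-minor-free graphs uses $2^{r^{O(r)}/\epsilon}$ trees.

We show that $(r/\epsilon)^{O(\min\{r,1/\epsilon\})}$ trees suffice. This is polynomial in $r$ for every fixed $\epsilon$, and polynomial in $1/\epsilon$ for every fixed $r$. We also prove that the exponent is optimal up to a constant factor in both regimes.

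The decomposition behind the construction also gives Steiner point removal for $K_r$-minor-free graphs with distortion $r^{O(1)}$, improving the previous bound of $2^{O(r\log r)}$.
\end{abstract}

\section{Introduction}

Many questions about distances are easy on trees. A tree cover carries the answers over to other metrics, at a cost proportional to the number of trees.

Let $(X,d)$ be a metric space. An edge-weighted tree $T$ with $X\subseteq V(T)$ is \emph{dominating} if $d_T\ge d$ on $X$.

\begin{definition}[Tree cover]
A \emph{tree cover} of $(X,d)$ with distortion $\alpha$ and size $k$ consists of dominating trees $T_1,\dots,T_k$ such that $\min_i d_{T_i}(x,y)\le\alpha\cdot d(x,y)$ for all $x,y\in X$.
\end{definition}

Bartal, Fandina and Neiman \cite{BFN19} posed two problems. The first asks for the best distortion of $k$ trees in $n$-point metrics. It is now known to be $n^{\Theta(1/k^2)}$ for constant $k$ \cite{CTX25,CHTX26,PPT26}. The second asks whether constantly many trees give distortion $1+\epsilon$ in planar and minor-free graphs. This paper is about the size of that constant.

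\subsection{Tree Covers for Minor-Free Graphs}

For $n$-vertex graphs with no $K_r$ minor, \cite{BFN19} obtained distortion $1+\epsilon$ with $O_r(\epsilon^{-2}\log^2n)$ trees. Chang, Conroy, Le, Milenkovi\'c, Solomon and Than removed the dependence on $n$. They use $O(\epsilon^{-3}\log(1/\epsilon))$ trees for planar graphs, $2^{(t/\epsilon)^{O(t)}}$ trees for graphs of treewidth $t$ \cite{CCL23}, and $2^{r^{O(r)}/\epsilon}$ trees for $K_r$-minor-free graphs \cite{CCL24}. If the distortion may be a large function of $r$, then three trees suffice \cite{LPTT26}.

\subsubsection{Our results}

Our main theorem replaces the doubly exponential dependence on $r$ by a polynomial one.

\begin{theorem}\label{thm:cover}
Let $r\ge3$ and $0<\epsilon\le1/2$. Every edge-weighted $K_r$-minor-free graph has a tree cover with distortion $1+\epsilon$ and size
\[
(r/\epsilon)^{O(\min\{r,\,1/\epsilon\})}.
\]
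For fixed $r$ the size is $O_r(\epsilon^{1-r}\log(1/\epsilon))$. The cover can be computed in polynomial time.
\end{theorem}

A cover of size $k$ gives a distance oracle with $O(kn)$ words and query time $O(k)$. So for every fixed $\epsilon$ we obtain a $(1+\epsilon)$-approximate oracle with $r^{O(1)}n$ words and query time $r^{O(1)}$.

The size cannot be made polynomial in both parameters at once.

\begin{theorem}\label{thm:lower}
Let $r\ge5$ and $0<\epsilon\le1/2$. Put $t=\lfloor(r-3)/2\rfloor$, $s=\lfloor1/(2\epsilon)\rfloor$ and $N=\binom{t+s}{t}$. There is an edge-weighted graph of treewidth at most $r-2$, and hence with no $K_r$ minor, in which every tree cover with distortion $1+\epsilon$ has size $\Omega(N/(s^2\log N))$.
\end{theorem}

When $r$ and $1/\epsilon$ exceed an absolute constant, the optimal size is therefore
\[
r^{\Theta(1/\epsilon)}\quad\text{if } r\ge\epsilon^{-2},
\qquad\text{and}\qquad
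(1/\epsilon)^{\Theta(r)}\quad\text{if } 1/\epsilon\ge r^2 .
\]
Between these ranges the two exponents may differ by a factor of $O(\log r)$, and we do not close this gap. Table~\ref{table} compares the bounds.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|}
\hline
Reference & Number of trees & Distortion\\
\hline\hline
\cite{BFN19} & $3^r$ & $O(r^4)$\\ \hline
\cite{LPTT26} & $3$ & $O_r(1)$\\ \hline
\cite{BFN19} & $O_r(\epsilon^{-2}\log^2n)$ & $1+\epsilon$\\ \hline
\cite{CCL24} & $2^{r^{O(r)}/\epsilon}$ & $1+\epsilon$\\ \hline
\textbf{New} & $(r/\epsilon)^{O(\min\{r,1/\epsilon\})}$ & $1+\epsilon$\\ \hline
\textbf{New} & $r^{\Omega(1/\epsilon)}$ needed, for $r\ge\epsilon^{-2}$ & $1+\epsilon$\\ \hline
\textbf{New} & $(1/\epsilon)^{\Omega(r)}$ needed, for $1/\epsilon\ge r^2$ & $1+\epsilon$\\ \hline
\end{tabular}
\caption{Tree covers for $K_r$-minor-free graphs.}\label{table}
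\end{table}

\subsection{Steiner Point Removal}

In the \emph{Steiner point removal} problem we are given a weighted graph $G$ and a set $K$ of terminals. The goal is a weighted minor $M$ of $G$ on the vertex set $K$ with $d_G\le d_M\le\alpha\cdot d_G$ on $K$. Gupta \cite{Gup01} achieved constant distortion $\alpha$ for trees. Filtser \cite{Fil20} reduced the problem to finding partitions into connected clusters in which short paths meet few clusters. Using a relaxed form of these partitions, \cite{CCL24} obtained distortion $2^{O(r\log r)}$ for $K_r$-minor-free graphs. To our knowledge this was the best bound that depends only on $r$.

\subsubsection{Our results}

\begin{theorem}\label{thm:spr}
For every edge-weighted $K_r$-minor-free graph and every set of terminals, Steiner point removal has a solution with distortion $r^{O(1)}$.
\end{theorem}

\subsection{Overview of Techniques}

We start from the buffered cop decomposition of \cite{CCL24}, which builds on \cite{And86,AGGNT14}. It arranges the graph in a rooted tree of \emph{supernodes}. Each supernode lies near a few shortest paths, and each subtree is attached to fewer than $r$ of its ancestors. The difficulty is that a short path from a given vertex can end at any of exponentially many ancestors.

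\medskip\noindent\textbf{Hubs.}
For every shortest path we want a nearby hub that both endpoints can find in a short list. The usual choice is a hub in the highest supernode on the path. We allow instead an interval of ancestors, which extends up to the highest supernode met by a small neighborhood of the path. Some node of this interval can be specified by $O(1/\epsilon)$ choices, each among polynomially many options. The two endpoints may arrive at different nodes. To make them agree, we rank the supernodes so that every such interval has a distinguished node, which is one of $r^{O(1)}$ candidates as seen from any other node of the interval.

\medskip\noindent\textbf{Links.}
A very short path may cross exponentially many supernodes. To bypass them, we give each new supernode direct links to the older ones near it. A link can bring the supernode near further old ones, but this process stops after fewer than $r^2$ rounds. The later growth of the buffers does not depend on the length of the links, so we can allow for it in advance.

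\medskip\noindent\textbf{Lower bound.}
Graphs of bounded treewidth contain doubly exponentially long \emph{ladders} of near and far pairs. A Ramsey argument shows that a small tree cover permits only short ladders.

\subsection{Related Work}

Conroy and Filtser \cite{CF25} constructed sparse covers of $K_r$-minor-free graphs with constant padding and overlap $r^{O(1)}$, following work on bounded treewidth \cite{FFI24}. Such covers determine distances only up to a constant factor. Our ranking of supernodes is inspired by the recursion on width in these papers.

The count in Lemma~\ref{lem:count} is the argument of Grohe et al.\ \cite{GKR18} for weak coloring numbers. It was applied to buffered cop decompositions by Filtser \cite{Fil24} and by Bourneuf and Pilipczuk \cite{BP25}. Our bound for fixed $r$ rests on this count, and our bound for fixed $\epsilon$ does not. The graphs in Theorem~\ref{thm:lower} are a version of the ladder constructions of Soko{\l}owski \cite{Sok21} and of \cite{BP25}.

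\subsection{Organization}

Section~\ref{sec:decomp} builds the decomposition. Sections~\ref{sec:cover}, \ref{sec:spr} and~\ref{sec:lower} prove Theorems~\ref{thm:cover}, \ref{thm:spr} and~\ref{thm:lower}, respectively. Section~\ref{sec:open} lists open problems.

\section{A Cop Decomposition with Short Links}\label{sec:decomp}

Let $G=(V,E)$ be a connected $K_r$-minor-free graph with positive edge lengths and shortest path metric $d$. Write $B(Z,\rho)=\{v:d(v,Z)\le\rho\}$. We identify a vertex set with the subgraph it induces. Fix $\gamma>0$ and put
\[
\Delta=4r^3\gamma .
\]

\noindent\textbf{Construction.}
We gradually assign the vertices to connected sets called \emph{pieces}, and group the pieces into \emph{supernodes}. An assigned vertex never moves. The words \emph{older} and \emph{younger} refer to the order of creation.

A \emph{region} is a connected component of the unassigned vertices. Each region carries a list of supernodes. Initially the only region is $V$, and its list is empty. As long as there is a region $H$, we apply one of the following steps to it. The regions that remain inside $H$ inherit the updated list.

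\medskip\noindent\emph{Growth step.}
Suppose that some supernode $X$ on the list is not adjacent to $H$. Delete $X$ from the list. Take the neighbors of $H$ that lie in supernodes younger than $X$, and grow a shortest path forest from them into $H$, up to distance $\gamma$. Every vertex reached joins the piece that contains its root.

\medskip\noindent\emph{Creation step.}
Otherwise create a supernode $\eta$. Put $H_\eta=H$, let $S_\eta$ be the current list, and then add $\eta$ to the list. We build $\eta$ one piece at a time. A piece $A$ is built from a current region $H_A\subseteq H$ and a shortest path $P_A$ of $H_A$, called its \emph{spine}.

For the first piece, $H_A=H$ and the spine is a single vertex. After that, while some $X\in S_\eta$ is not adjacent to $\eta$, let $H_A$ be a component of $H\setminus\eta$ adjacent to $X$. Since $H$ is connected, $H_A$ is also adjacent to $\eta$. Let $P_A$ be a shortest path in $H_A$ from a neighbor of $\eta$ to a neighbor of $X$.

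Given $H_A$ and $P_A$, do the following separately for each vertex $p\in P_A$.
\begin{quote}
Start with $K_p=\{p\}$, and with all older pieces unmarked. While there is a path of length at most $3r\gamma$ from $K_p$ to an unmarked older piece $A'$, with all vertices but the last in $H_A$, add those vertices to $K_p$ and mark $A'$.
\end{quote}
The sets $K_p$ may overlap. Their union is the \emph{core} of $A$, and we assign it to $A$.

\medskip
The growth step is that of \cite{CCL24}; the sets $K_p$ are new. Each step assigns a vertex or shortens a list, so the process ends.

By induction, all pieces and supernodes are connected. Also, the list of a region contains every supernode adjacent to it, and its members are pairwise adjacent. So $S_\eta$ and $H_\eta$ form a clique minor, and $|S_\eta|\le r-2$. Hence a supernode has at most $r-1$ pieces. Write $S^+_\eta=S_\eta\cup\{\eta\}$. The supernodes of $S_\eta^+$ have fewer than $r^2$ pieces in total.

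From now on, pieces and supernodes mean their final vertex sets. The sets $H_\eta$ are laminar, and so they define a rooted tree on the supernodes. Write $\nu\preceq\eta$ if $H_\nu\subseteq H_\eta$, that is, if $\eta$ equals $\nu$ or is an ancestor of it. The \emph{domain} $D_\eta$ is the union of all $\nu\preceq\eta$. Note that $D_\eta\subseteq H_\eta$.

\begin{lemma}\label{lem:basic}
The decomposition has the following properties.
\begin{enumerate}
\item[a.] If $X\in S_\nu$, then $\nu\prec X$, and $X\in S_{\nu'}$ whenever $\nu\preceq\nu'\prec X$.
\item[b.] Every edge leaving $D_\nu$ ends in a supernode of $S_\nu$.
\item[c.] If $\nu\prec X$ and a path of length at most $\gamma$ in $D_X$ joins $D_\nu$ to $X$, then $X\in S_\nu$.
\item[d.] Every vertex of a piece $A$ is joined inside $A$ to the core by a path of length at most $r\gamma$, and to the spine by a path of length at most $\Delta$.
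\end{enumerate}
\end{lemma}
\begin{proof}
(a) A supernode enters a list only when it is created.

(b) The neighbors of $H_\nu$ lie in supernodes of $S_\nu$. Each vertex of $H_\nu$ is assigned to a supernode on the list of a region inside $H_\nu$. So it ends up in $D_\nu$ or in a supernode of $S_\nu$.

(c) Suppose that $X\notin S_\nu$. Then $X$ was deleted in a growth step on some region $H\supseteq H_\nu$, before $\nu$ was created. No vertex of $H$ ever joins $X$, so the path must leave $H$. Its first vertex outside $H$ was already assigned at that step. This vertex lies in $D_X$, and not in $X$, because $X$ was not adjacent to $H$. So it lies in a supernode younger than $X$. The growth step therefore assigned the first vertex of the path. This is impossible, since that vertex is in $H_\nu$.

(d) Let $A$ belong to $\eta$. A vertex added to $A$ in a growth step on $H$ is within distance $\gamma$ of its root, inside $A$. If the root is not in the core, it was added in an earlier growth step, on a region containing $H$. Following roots in this way gives growth steps on nested regions inside $H_\eta$. They delete distinct supernodes older than $\eta$, all of which are in $S_\eta$. So there are at most $r-2$ of them.

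Fewer than $r^2$ pieces are adjacent to $H_A$ when $A$ is built. So each $K_p$ is formed in fewer than $r^2$ rounds, and it has radius at most $3r^3\gamma$ around $p$. Finally, $3r^3\gamma+r\gamma\le\Delta$.
\end{proof}

For a connected set $Z$, let $\tp(Z)$ be the oldest supernode that meets $Z$.

\begin{observation}\label{obs:top}
Let $Z$ be connected. Then $Z\subseteq D_{\tp(Z)}$. If $A$ is the oldest piece that meets $Z$, then $Z\cup A\subseteq H_A$.
\end{observation}
\begin{proof}
The first statement follows from Lemma~\ref{lem:basic}(b). For the second, $Z\cup A$ is connected and contains $P_A$, and all its vertices were unassigned just before $A$ was built.
\end{proof}

\noindent\textbf{Clusters.}
On each spine $P_A$ choose a maximal set of \emph{centers} whose pairwise distances along $P_A$ exceed $\Delta$. Grow a shortest path forest in $A$ from the centers, and call its trees \emph{clusters}. By Lemma~\ref{lem:basic}(d), each cluster has radius at most $2\Delta$.

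A vertex $u$ \emph{reaches} a cluster $C\subseteq A$ \emph{within} $\rho$ if some walk of length at most $\rho$ from $u$ to $C$ meets no piece older than $A$.

\begin{lemma}\label{lem:spine}
Let $A$ be a piece.
\begin{enumerate}
\item[a.] A vertex reaches at most $2\rho/\Delta+5$ clusters of $A$ within $\rho$.
\item[b.] If $a,b\in A$ are joined by a walk of length $\rho$ that meets no piece older than $A$, then they are joined inside $A$ by a path of length at most $\rho+4\Delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Observation~\ref{obs:top} the walks in question lie in $H_A$, where $P_A$ is a shortest path. In (a), any two centers of reached clusters are thus within $2\rho+4\Delta$ along $P_A$, and centers are more than $\Delta$ apart. In (b), join $a$ and $b$ to the spine by Lemma~\ref{lem:basic}(d). The two spine vertices are within $\rho+2\Delta$ along $P_A$.
\end{proof}

A walk of length $\rho$ can be cut greedily into at most $2\rho/\gamma+1$ \emph{segments}, each of which is a single edge or has length at most $\gamma$. Indeed, two consecutive greedy segments have total length more than $\gamma$. A \emph{jump} is a move from a supernode $\nu$ to a member of $S_\nu$.

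\begin{lemma}\label{lem:jump}
Let $\sigma$ be a walk of length at most $\rho$ that starts in $D_\nu$. Then at most $2\rho/\gamma+1$ jumps lead from $\nu$ to the older of $\nu$ and $\tp(\sigma)$.
\end{lemma}
\begin{proof}
Let $X_0=\nu$, and let $X_i$ be the older of $\nu$ and the top of the first $i$ segments. These segments lie in $D_{X_i}$, and $X_i\preceq X_{i+1}$. If $X_{i+1}\ne X_i$, then segment $i+1$ starts in $D_{X_i}$, stays in $D_{X_{i+1}}$ and meets $X_{i+1}$. So $X_{i+1}\in S_{X_i}$ by Lemma~\ref{lem:basic}(b) or (c).
\end{proof}

\begin{lemma}[\cite{GKR18}]\label{lem:count}
From a given supernode, at most $\binom{m+r-2}{r-2}\le(m+1)^{r-2}$ supernodes are accessible by at most $m$ jumps.
\end{lemma}
\begin{proof}
Let $Y_0,\dots,Y_j=X$ be a sequence of jumps, with $j\le m$. Starting at $Y_0$, jump greedily: from $Y\prec X$ go to the oldest member of $S_Y$ that is $\preceq X$. If $Y_i\preceq Y\prec Y_{i+1}$, then $Y_{i+1}\in S_Y$ by Lemma~\ref{lem:basic}(a). So the greedy jump exists, and we arrive at $X$ after at most $m$ jumps.

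Each greedy jump is determined by the number of members of $S_Y$ older than $X$. These numbers lie in $\{0,\dots,r-3\}$, and they are nondecreasing by Lemma~\ref{lem:basic}(a). There are $\binom{m+r-2}{r-2}$ such sequences of length at most $m$.
\end{proof}

\section{$(1+\epsilon)$-Distortion Tree Covers for Minor-Free Graphs}\label{sec:cover}

We first treat a single scale. Fix an integer $\ell\ge8$. A \emph{blob} is a set $Z\subseteq V$ that induces a connected subgraph of diameter at most $\ell\Delta$. Put
\[
q=r^2(8\ell+5),\qquad M=\min\bigl\{2q^{\ell},\ (24r^3\ell+2)^{r-2}\bigr\}.
\]

\begin{lemma}\label{lem:hubs}
Every blob $Z$ can be given a \emph{hub} $h(Z)\in V$ with $d(h(Z),Z)\le7\Delta$, and the hubs can be colored with $O(r^6\ell M)$ colors, so that the following holds. If two blobs intersect and their hubs have the same color, then their hubs are equal.
\end{lemma}

We prove this in the next two subsections. We will use the following consequence of Lemma~\ref{lem:spine}(a): for every vertex $p$ and supernode $\nu$,
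\begin{equation}\label{eq:q}
\text{$p$ reaches at most $q$ clusters of the supernodes in $S_\nu^+$ within $4\ell\Delta$.}
\end{equation}

\subsection{Ranking the Supernodes}

We define a \emph{level} for each supernode, from the root down. The root has level $0$. For any other $\nu$, let $a_j(\nu)$ be its nearest proper ancestor of level at most $j$, and put
\[
\lev(\nu)=\min\bigl\{j\ge0:\ |\{X\in S_\nu: X\succeq a_j(\nu)\}|\le j\bigr\}.
\]
Levels are at most $r-2$, because $|S_\nu|\le r-2$. For $\nu\preceq\nu'$, the \emph{interval} $[\nu,\nu']$ is the set of all $\mu$ with $\nu\preceq\mu\preceq\nu'$.

\begin{lemma}\label{lem:level}
Suppose that at most $m$ jumps lead from $\nu$ to $\nu'$, where $m\ge1$. Then at most $m$ supernodes of $I=[\nu,\nu']$ attain the minimum level in $I$.
\end{lemma}
\begin{proof}
Let $j$ be the minimum level. It suffices to show that for each of the jumps, say from $Y$ to $X$, the interval $[Y,X]$ has at most one supernode of level $j$.

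Suppose that it has two, $\mu\prec\mu'$. Then $X\in S_\mu$ by Lemma~\ref{lem:basic}(a), and $X\succeq\mu'\succeq a_j(\mu)$. If $j=0$, this contradicts $\lev(\mu)=0$.

Let $j\ge1$. Since $\lev(\mu)>j-1$, at least $j$ members of $S_\mu$ are $\succeq a_{j-1}(\mu)$. The supernode $a_{j-1}(\mu)$ lies above $I$, by the minimality of $j$. So these $j$ members are proper ancestors of $X$. Together with $X$, they give $j+1$ members of $S_\mu$ that are $\succeq a_j(\mu)$. This contradicts $\lev(\mu)=j$.
\end{proof}

\subsection{Choosing and Coloring the Hubs}

\noindent\textbf{Construction.}
For a blob $Z$, put
\[
\tp^+(Z)=\tp(B(Z,5\Delta)),\qquad I(Z)=[\tp(Z),\tp^+(Z)].
\]
Let $\nu(Z)$ be a supernode of minimum level in $I(Z)$. A shortest path from $Z$ to $\tp^+(Z)$ has length at most $5\Delta$ and lies in $B(Z,5\Delta)$. By Lemmas~\ref{lem:jump} and~\ref{lem:level},
\begin{equation}\label{eq:m}
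\text{at most $m=40r^3+1$ supernodes of $I(Z)$ have the same level as $\nu(Z)$.}
\end{equation}

Write $\nu=\nu(Z)$, and note that $Z\subseteq D_\nu$. If $Z$ meets $\nu$, let $z$ be a vertex of $Z$ in the oldest piece that meets $Z$. Otherwise follow the shortest path above, and let $z$ be its first vertex outside $D_\nu\setminus\nu$. The hub $h(Z)$ is the center of the cluster containing $z$. Thus $d(h(Z),Z)\le7\Delta$.

Let $A$ and $X$ be the piece and the supernode containing $h(Z)$. In both cases we have:
\begin{enumerate}
\item[(H1)] $X\in S^+_{\nu(Z)}$ and $X\preceq\tp^+(Z)$.
\item[(H2)] Every $u\in Z$ is joined to $h(Z)$ by a walk of length at most $(\ell+7)\Delta\le2\ell\Delta$ that meets no piece older than $A$. In particular, this walk lies in $D_X$.
\end{enumerate}

\begin{proof}[Proof of Lemma~\ref{lem:hubs}]
Two distinct hubs \emph{conflict} if they are the hubs of two intersecting blobs. Fix a hub $p$, lying in a piece $A$ of a supernode $X$. We show that $p$ conflicts with $O(r^6\ell M)$ hubs that lie in $A$ or in older pieces. Greedy coloring, from the oldest piece to the youngest, then proves the lemma.

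Let $p=h(Z)$ and $p'=h(Z')$, and let $u\in Z\cap Z'$. Suppose that $p'$ lies in a piece that is not younger than $A$, and let $X'$ be its supernode. By (H2), both $D_X$ and $D_{X'}$ contain $u$. With (H1) this gives
\begin{equation}\label{eq:order}
X\preceq X'\preceq\tp^+(Z').
\end{equation}
Let $\pi$ be a path in $Z'$, of length at most $\ell\Delta$, from $u$ to a vertex of $\tp(Z')$.

\medskip\noindent\emph{Step 1. There is a set of at most $M$ supernodes $\mu\succeq X$, depending only on $p$, one of which lies in $I(Z')$.}

We give one such set for each term in the definition of $M$.

For the first term, we define vertices $p_i$, supernodes $\mu_i$, and vertices $x_i$ of $\pi$. We maintain that $X\preceq\mu_i\preceq\tp^+(Z')$, and that a walk of length at most $2\ell\Delta$ in $D_{\mu_i}$ joins $p_i$ to $x_i$. By (H2) and \eqref{eq:order}, we may start with $(p_0,\mu_0,x_0)=(p,X,u)$.

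If the part of $\pi$ after $x_i$ stays in $D_{\mu_i}$, we stop. In this case $\tp(Z')\preceq\mu_i$, so $\mu_i\in I(Z')$.

Otherwise let $x_{i+1}$ be the first vertex of $\pi$ after $x_i$ that is outside $D_{\mu_i}$. It lies in a supernode of $S_{\mu_i}$. Let $p_{i+1}$ be the center of its cluster, and put
\[
\mu_{i+1}=\tp(B(p_{i+1},3\Delta)).
\]
Then $\mu_{i+1}\succ\mu_i$. The ball is contained in $B(Z',5\Delta)$, so $\mu_{i+1}\preceq\tp^+(Z')$. The ball also contains a path of length at most $2\Delta$ from $p_{i+1}$ to $x_{i+1}$. So the invariant is preserved.

For $i\ge1$ we have $B(x_i,\Delta)\subseteq B(p_i,3\Delta)\subseteq D_{\mu_i}$, and hence $d(x_i,x_{i+1})>\Delta$. So we stop at some index $i\le\ell$. The vertex $p_i$ reaches the cluster of $p_{i+1}$ within $3\ell\Delta$, by walking to $x_i$ and then along $\pi$. By \eqref{eq:q}, there are at most $q$ possibilities for $p_{i+1}$ given $(p_i,\mu_i)$, and $p_{i+1}$ determines $\mu_{i+1}$. So the final supernode has at most $\sum_{i\le\ell}q^i\le2q^\ell$ possible values.

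For the second term, let $\mu$ be the older of $X$ and $\tp(Z')$. It lies in $I(Z')$ by \eqref{eq:order}. It is the top of the walk that goes from $p$ to $u$ as in (H2) and then follows $\pi$. This walk has length at most $3\ell\Delta$. By Lemma~\ref{lem:jump}, at most $24r^3\ell+1$ jumps lead from $X$ to $\mu$. Now apply Lemma~\ref{lem:count}.

\medskip\noindent\emph{Step 2. There is a set of at most $2mrM+1$ supernodes $\nu$, depending only on $p$, such that $X'\in S_\nu^+$ for one of them.}

Let $\nu'=\nu(Z')$, so that $X'\in S^+_{\nu'}$. The domains of $\nu'$ and $X$ both contain $u$, so these two supernodes are comparable. If $\nu'\prec X$, then $X'\in S_X^+$ by \eqref{eq:order} and Lemma~\ref{lem:basic}(a), and we take $\nu=X$.

Otherwise $\nu'$ lies on the tree path from $X$ to the root. So does the supernode $\mu\in I(Z')$ from Step 1. The part of this path between $\mu$ and $\nu'$ is contained in $I(Z')$. By \eqref{eq:m}, $\nu'$ is among the first $m$ supernodes of its level that we meet when moving from $\mu$ along the path, in one of the two directions. This leaves at most $2mr$ possibilities for each $\mu$.

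\medskip\noindent\emph{Step 3.}
Applying (H2) to $Z$ and to $Z'$ shows that $p$ reaches the cluster of $p'$ within $4\ell\Delta$. By Step 2 and \eqref{eq:q}, there are at most $(2mrM+1)q=O(r^6\ell M)$ possibilities for $p'$.
\end{proof}

\subsection{From Hubs to Trees}

As in \cite{BFN19}, each tree is built from the bottom up and uses well separated scales.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
Let $\ell$ be the smallest power of two with $\ell\ge80/\epsilon$, and define $g$ by $2^g=4\ell$. The \emph{scale} of a pair $x\ne y$ is the integer $i$ with
\[
\ell\,2^{i-2}<d(x,y)\le\ell\,2^{i-1}.
\]
Let $Z_{xy}$ be the union of $B(x,2^i)$, $B(y,2^i)$ and a shortest path from $x$ to $y$. This is a blob for $\Delta=2^i$. Apply Lemma~\ref{lem:hubs} at each scale that occurs, using the same set of colors.

For an integer $i$ and a color $c$, define $f_{i,c}\colon V\to V$ as follows. If $z$ lies in a blob $Z_{xy}$ of scale $i$ whose hub has color $c$, let $f_{i,c}(z)$ be that hub. Otherwise let $f_{i,c}(z)=z$. By Lemma~\ref{lem:hubs} this is well defined, and $d(z,f_{i,c}(z))\le(\ell+7)2^i\le2\ell\,2^i$.

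\medskip\noindent\textbf{Construction of trees.}
Fix a color $c$ and a residue $j$ modulo $g$. The tree $T_{c,j}$ has a vertex $(z,i)$ for every $z\in V$ and every $i\equiv j\pmod g$, in a finite range that extends at least $g$ beyond all scales in both directions. Join $(z,i)$ to its parent $(f_{i,c}(z),i+g)$, and join the vertices of the highest layer by an arbitrary tree. An edge between copies of $z$ and $z'$ gets length $d(z,z')$. Identify $V$ with the lowest layer. The tree is dominating by the triangle inequality.

\medskip\noindent\textbf{Analysis.}
Let $x,y$ have scale $i$, let $h=h(Z_{xy})$ have color $c$, and take $T=T_{c,j}$ with $j\equiv i$. Let $(x',i)$ and $(y',i)$ be the ancestors of $x$ and $y$ in layer $i$. The path in $T$ from $x$ to $(x',i)$ has length at most
\[
\sum_{a\ge1}2\ell\,2^{i-ag}=\frac{2\ell}{4\ell-1}\,2^i\le2^i,
\]
and the same holds for $y$. So $x',y'\in Z_{xy}$, and both ancestors have the parent $(h,i+g)$. The hub is within $8\cdot2^i$ of a shortest path from $x$ to $y$. Hence
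\[
d_T(x,y)\le 4\cdot2^i+d(x,h)+d(h,y)\le d(x,y)+20\cdot2^i\le(1+\epsilon)\,d(x,y).
\]

There are $O(r^6\ell M\log\ell)$ trees, which gives both size bounds. Only $O(n^2)$ scales and blobs are used, and the greedy coloring needs only the conflicts among these blobs. In all other layers $f_{i,c}$ is the identity, so those layers can be skipped. The running time is therefore polynomial.
\end{proof}

\section{Steiner Point Removal with Polynomial Distortion}\label{sec:spr}

\begin{definition}[\cite{CCL24}]
A \emph{$\beta$-approximate $(\tau,R)$-scattering partition} of $G$ divides $V$ into connected clusters of diameter at most $R$, with the following property. Any two vertices at distance at most $R$ are joined by a path that has length at most $\beta R$, uses only edges of length at most $R$, and meets at most $\tau$ clusters.
\end{definition}

\begin{theorem}[\cite{CCL24}, extending \cite{Fil20}]\label{thm:reduction}
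Suppose that every induced subgraph of $G$ has a $\beta$-approximate $(\tau,R)$-scattering partition for every $R>0$. Then, for every set of terminals, Steiner point removal in $G$ has a solution whose distortion is polynomial in $\beta$ and $\tau$.
\end{theorem}

We show that the clusters of Section~\ref{sec:decomp} form such a partition with $\beta,\tau=O(r^5)$. This is where the sets $K_p$ are used.

\begin{lemma}\label{lem:link}
Let $a$ and $b$ lie in pieces $A$ and $A'$, where $A'=A$ or $A'$ is older than $A$. Suppose that they are joined by a path $\sigma$ of length at most $\gamma$ on which no vertex, except possibly $b$, lies in a piece older than $A$. Then they are joined by a walk of length at most $9\Delta$ that meets $O(1)$ clusters.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:spine}(a), a walk of length $O(\Delta)$ inside one piece meets $O(1)$ clusters. So the case $A'=A$ follows from Lemma~\ref{lem:spine}(b).

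Let $A'$ be older than $A$. By Lemma~\ref{lem:basic}(d), a path of length at most $r\gamma$ in $A$ joins $a$ to one of the sets $K_p$ of $A$. Likewise, a path of length at most $r\gamma$ in $A'$ joins $b$ to the core of $A'$. Together with $\sigma$, these form a walk of length at most $3r\gamma$ from $K_p$ to the core of $A'$.

Consider the first vertex of this walk that was assigned before $A$ was built. It lies in $A'$, which is the only piece on the walk that is older than $A$. The vertices before it lie in $H_A$. So the construction of $K_p$ could not have stopped with $A'$ unmarked.

Since $A'$ was marked, a path of length at most $3r^3\gamma$ leads from $p$, through $K_p$, to a vertex $b'\in A'$. This gives a walk of length at most $2\Delta$ from $a$ to $b'$ that lies in $A$ except for its last vertex. Reversing it and appending $\sigma$, we get a walk of length at most $3\Delta$ from $b'$ to $b$ that meets no piece older than $A'$. By Lemma~\ref{lem:spine}(b), a path of length at most $7\Delta$ inside $A'$ joins $b'$ to $b$. The required walk goes from $a$ to $b'$ and then to $b$.
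\end{proof}

\begin{lemma}\label{lem:short}
The ends of a path of length at most $\gamma$ are joined by a concatenation of at most $2r^2$ walks, each of which has length at most $9\Delta$ and meets $O(1)$ clusters.
\end{lemma}
\begin{proof}
Split the path at a vertex $w$ of its oldest piece. It suffices to join each end $u$ to $w$ by at most $r^2$ such walks.

Put $a_0=u$. Moving from $a_i$ towards $w$, let $a_{i+1}$ be the first vertex whose piece is older than that of $a_i$. The last of these vertices, $a_j$, lies in the piece of $w$. Lemma~\ref{lem:link} applies to each pair $a_i,a_{i+1}$, and to the pair $a_j,w$.

Let $\eta$ be the supernode of $u$. The supernode of $a_i$ is the top of the subpath from $u$ to $a_i$. By Observation~\ref{obs:top} and Lemma~\ref{lem:basic}(c), it belongs to $S^+_\eta$. The vertices $a_0,\dots,a_j$ thus lie in distinct pieces of supernodes in $S_\eta^+$, and so $j+1\le r^2$.
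\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spr}]
Given $R$, build the decomposition with $\Delta=R/9$. The clusters are connected and have diameter at most $4\Delta\le R$.

A shortest path of length at most $R$ has $O(r^3)$ segments. Keep each segment that is a single edge, and replace the others using Lemma~\ref{lem:short}. The resulting walk has length $O(r^5R)$, meets $O(r^5)$ clusters, and uses no edge longer than $R$. It contains a path with the same ends and the same properties.

This applies to each component of each induced subgraph of $G$, so Theorem~\ref{thm:reduction} completes the proof.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We construct graphs with two kinds of edges, \emph{steps} and \emph{rungs}. Every vertex has an integer height, and a step joins vertices of consecutive heights. An \emph{ascending path} consists of steps along which the height increases. A single vertex counts as an ascending path.

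\begin{lemma}\label{lem:ladder}
For all $t,s\ge0$ there is a connected graph $G(t,s)$ of treewidth at most $2t+1$, with heights in $[-s,s]$, that contains rungs $a_1b_1,\dots,a_Lb_L$ with $L=2^{\binom{t+s}{t}}$, such that:
\begin{enumerate}
\item[a.] every $a_i$ has height $-s$, and every $b_i$ has height $s$;
\item[b.] there is an ascending path from $a_i$ to $b_j$ if $i<j$, and there is none if $i=j$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $t=0$ or $s=0$, take an ascending path of $2s$ steps from $a_1$ to $b_2$. Attach new vertices $b_1$ and $a_2$ by the rungs $a_1b_1$ and $a_2b_2$.

Otherwise start with an outer copy of $G(t,s-1)$. For each of its listed rungs $a_ib_i$, add an inner copy of $G(t-1,s)$, with listed rungs $a_{i,p}b_{i,p}$. For all $p$, join $a_{i,p}$ to $a_i$ and $b_i$ to $b_{i,p}$ by steps. The new list consists of the rungs $a_{i,p}b_{i,p}$ in lexicographic order. Its length is correct by Pascal's identity.

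An ascending path from $a_{i,p}$ to $b_{j,p'}$ either stays in one inner copy, or runs through the outer copy from $a_i$ to $b_j$. So (b) follows by induction.

An inner copy together with $a_i$ and $b_i$ has treewidth at most $(2t-1)+2$. It is glued to the outer copy along the edge $a_ib_i$, so the whole graph has treewidth at most $2t+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
In $G(t,s)$, give all steps length $1$ and all rungs length $2s+2$. Then
\[
d(a_i,b_j)=2s\quad\text{for } i<j,\qquad d(a_i,b_i)=2s+2 .
\]
Take a cover by $k$ trees with distortion $1+\epsilon$. Root each tree and view its edges as line segments. Mark the points whose distance from the root is a multiple of $1/4$.

For $i<j$, choose a tree $T$ with $d_T(a_i,b_j)\le2s(1+\epsilon)\le2s+1$. Let $w_{ij}$ be the lowest marked common ancestor of $a_i$ and $b_j$ in $T$. Color the pair $\{i,j\}$ by the triple $(T,\alpha,\beta)$, where
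\[
\alpha=\lfloor4\,d_T(a_i,w_{ij})\rfloor,\qquad \beta=\lfloor4\,d_T(b_j,w_{ij})\rfloor .
\]
The point $w_{ij}$ is less than $1/4$ above the lowest common ancestor, so $\alpha+\beta<8s+6$. Hence the number $c$ of colors is at most $k(8s+6)^2$. Given the color, $w_{ij}$ is determined by $a_i$ alone, and also by $b_j$ alone.

Suppose that $i<j<l$ form a monochromatic triangle. Then $w_{ij}=w_{il}=w_{jl}$, and therefore
\[
d_T(a_j,b_j)\le d_T(a_j,w_{jl})+d_T(w_{ij},b_j)<\frac{\alpha+\beta+2}{4}<2s+2 .
\]
This contradicts domination.

Every $c$-coloring of the pairs of a set of $3\cdot c!$ elements has a monochromatic triangle \cite{GG55}. Thus $2^N<3\cdot c!$. This gives $c=\Omega(N/\log N)$, and so $k=\Omega(N/(s^2\log N))$.
\end{proof}

\section{Open Problems}\label{sec:open}

\begin{enumerate}
\item For $\epsilon=1/r$, our bounds on the number of trees are $2^{\Omega(r)}$ and $2^{O(r\log r)}$. Which is correct?
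\item Our trees use Steiner points and are not subgraphs of $G$. Does Theorem~\ref{thm:cover} hold for spanning trees?
\item Every metric on $r-1$ points comes from a $K_r$-minor-free graph. For a large constant $k$, do all $K_r$-minor-free graphs have covers by $k$ trees with distortion $r^{O(1/k^2)}$, as these metrics do?
\item Can the distortion in Theorem~\ref{thm:spr} be made polylogarithmic in $r$?
\end{enumerate}

\end{document}
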